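# Attractive spin systems are local at every temperature, with consequences for causal inference under interference

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of every attractive pairwise spin system is a sum of radius-$r$ local terms, up to an error $O(1/r)$ per unit of interaction strength. This holds on every graph, at every temperature, and for arbitrary external fields. The rate is optimal. It follows that the free energy converges along locally convergent graph sequences, and that the Bethe formula is asymptotically exact on locally tree-like graphs. Both conclusions extend to the ferromagnetic Potts model. We also give a linear-time sampler with arbitrarily small relative entropy per site. For the chain-graph model of network interference, this gives almost linear-time causal effect estimation on arbitrary networks with nonnegative interactions, with no high-temperature or mean-field assumption.

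## 1. Introduction

In the chain-graph model of interference [TFS21], the outcomes of $n$ units form an Ising-type random field. Treatments and covariates act as external fields of both signs. Causal effects are expectations under this field, and the difficulty is to compute them.

Bhattacharya and Sen [BS24] did so for mean-field and Gaussian interaction matrices at high temperature, and asked what happens at low temperature. In [BS25] they obtained low-temperature algorithms and population limits for dense graphs and Gaussian matrices. They also gave evidence that no efficient algorithm handles all signed interactions. This leaves open the basic case of a general network, such as a sparse social graph, with strong positive peer effects.

Behind this lies an older question. Is the free energy of a ferromagnet with fields of both signs determined by the local structure of the graph? At low temperature correlations need not decay, several phases compete, and the boundary of a ball can be as large as its interior. We show that the answer is nevertheless yes.

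### 1.1 Spin systems

An *attractive model* consists of a finite simple graph $G=(V,E)$ on $n$ vertices, the spin set $S=\{1,\dots,q\}$ with $q\ge2$, and an energy
$$H(y)=\sum_{i\in V}u_i(y_i)+\sum_{ij\in E}w_{ij}\,\psi_{ij}(y_i,y_j).$$
The functions $u_i:S\to\mathbb R$ are arbitrary, and $w_{ij}>0$. Each $\psi_{ij}:S^2\to[-1,1]$ is supermodular, meaning that $\psi_{ij}(a+1,b)-\psi_{ij}(a,b)$ is nondecreasing in $b$. The main example is the ferromagnetic Ising model with arbitrary fields. Put
$$Z=\sum_ye^{H(y)},\qquad P=e^H/Z,\qquad d_i=\sum_{j\sim i}w_{ij},\qquad D=\sum_id_i .$$
Let $B_r(i)$ be the isomorphism class of the induced ball of radius $r$ rooted at $i$, with its marks $u,w,\psi$.

**Theorem 1 (locality).** For every $q\ge2$ and $r\ge2$ there is a function $\Phi_r$ of rooted marked balls such that every attractive model satisfies
$$0\le\log Z-\sum_{i\in V}\Phi_r(B_r(i))\le\frac{5qD}{r}.$$
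The function $\Phi_r$ is continuous in the marks, and $|\Phi_r(B_r(i))|\le C_q+\|u_i\|_\infty+d_i$. No function of $r$-balls has absolute error at most $D/(65r)$ on all attractive models, even for $q=2$.

The *Bethe partition function* is defined by
$$\log Z_B=\max_b\Big\{\sum_i\big[\langle b_i,u_i\rangle+\mathrm{Ent}(b_i)\big]+\sum_{ij\in E}\big[w_{ij}\langle b_{ij},\psi_{ij}\rangle-\mathrm{KL}(b_{ij}\|b_i\otimes b_j)\big]\Big\}.$$
The maximum is over laws $b_i$ on $S$ and couplings $b_{ij}$ of $b_i$ and $b_j$.

A sequence of possibly random models *converges locally* if, for a uniform root $o$, the ball $B_r(o)$ converges in law for every $r$. This is Benjamini–Schramm convergence.

**Theorem 2 (thermodynamic limit and Bethe formula).**

(a) Suppose attractive models converge locally and $d_o+\|u_o\|_\infty$ is uniformly integrable. Then $n^{-1}\mathbb E\log Z$ converges, and its limit depends only on the local limit.

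(b) Let $\mathrm{cyc}_r$ be the total weight of the edges lying on cycles of length at most $2r+1$. For every attractive model and $r\ge2$,
$$|\log Z-\log Z_B|\le 5qD/r+2\,\mathrm{cyc}_r .$$
In particular, if the local limit in (a) is a tree, then $\mathbb E|\log Z-\log Z_B|=o(n)$.

(c) The conclusion of (a) holds for the hard-core model at every fugacity, on locally convergent bipartite graphs with uniformly integrable degrees.

For example, the Bethe formula is asymptotically exact for the random-field Ising model on sparse Erdős–Rényi graphs, at every temperature and for every integrable field distribution.

Running times below count arithmetic operations, elementary functions and random draws at unit cost.

**Theorem 3 (linear-time sampling).** For every attractive model and every $N\ge1$, one can generate $\hat Y\in S^V$ in time $O(|E|+n(q+N)2^N)$ such that
$$\mathrm{KL}\big(\mathrm{Law}(\hat Y)\,\|\,P\big)\le D\sqrt{2\log q/N}.$$
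After preprocessing, each coordinate is computed from at most $2^{N-1}$ vertices, whatever the size and degrees of the graph.

The next theorem concerns the random-cluster partition function $Z_{RC}=\sum_{F\subseteq E}q^{\mathrm{comp}(F)}\lambda^{|F|}$. Here $q\ge1$ is real, $\lambda>0$, and $\mathrm{comp}(F)$ counts the components of $(V,F)$. For integer $q$ and $\lambda=e^\beta-1$, this is the partition function of the ferromagnetic Potts model.

**Theorem 4 (random-cluster and Potts models).** For every integer $R\ge1$ there is a function $\Phi$ of balls of radius $r=O(R^3)$ such that every graph satisfies
$$\Big|\log Z_{RC}-\sum_i\Phi(B_r(i))\Big|\le\frac{2(n+|E|)\log q}{R}.$$
Hence $n^{-1}\log Z_{RC}$ converges along every deterministic locally convergent sequence with uniformly integrable degrees. If the limit is a tree, the Potts model satisfies $\log Z-\log Z_B=o(n)$.

### 1.2 Causal effects

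Unit $i$ has a treatment $t_i\in\{\pm1\}$, covariates $x_i\in[-1,1]^p$ and an outcome $y_i\in[-1,1]$. Given $(t,x)$, the outcomes have law
$$P_{\vartheta,t,x}(dy)\propto\exp\Big(\tfrac12y^\top Ay+\sum_iy_i(\alpha+\tau t_i+\theta^\top x_i)\Big)\prod_i\mu(dy_i).$$
The matrix $A$ and the nondegenerate probability measure $\mu$ are known, and one-dimensional $\mu$-integrals have unit cost. The parameter $\vartheta=(\alpha,\tau,\theta)$ is unknown and lies in a compact box $\Theta$. The model of [BS24] is the case $\alpha=0$.

We observe one sample $(Y,T,X)$ and make two assumptions.

* **Network.** $A$ is symmetric with zero diagonal, $A_{ij}\ge0$, and $\sum_{i,j}A_{ij}\le\kappa n$. The constant $\kappa$ is arbitrary, and $\|A\|\le\kappa$ suffices. We write $E$ for the edge set of $A$.
* **Design.** The law of $(T,X)$ does not depend on $\vartheta$. The vectors $\zeta_i=(1,T_i,X_i)$ satisfy $\lambda_{\min}(n^{-1}\sum_i\zeta_i\zeta_i^\top)\ge c>0$ with probability $1-o(1)$.

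An *intervention* is a law $\Pi$ for $(t,x)$. Let $m_\Pi$ be the expectation of $n^{-1}\sum_iY_i$ under it. We write $\Pi=\mathrm u$ when $t$ is uniform and $\Pi=0$ when $t\equiv-1$. In both cases the $x_i$ are i.i.d. from a known law, independently of $t$. By [BS24, Lemma 1.1], the direct and indirect effects are
$$\mathrm{DE}=\frac2n\,\mathbb E_{\mathrm u}\sum_it_iY_i,\qquad \mathrm{IE}=m_{\mathrm u}-m_0-\tfrac12\mathrm{DE}.$$

The function $m_\Pi$ is nondecreasing in $\alpha$, and $\mathrm{DE}$ is nondecreasing in $\tau$, because the derivatives are variances. Define
$$\omega_\Pi(s)=m_\Pi(\alpha+s)-m_\Pi(\alpha-s).$$
This is small unless the mean outcome jumps near $\alpha$, that is, unless there is a first-order phase transition. Monotonicity and boundedness give, for every network,
$$\int\omega_\Pi(s)\,d\alpha\le4s,\qquad\int\big[\mathrm{DE}(\tau+s)-\mathrm{DE}(\tau-s)\big]\,d\tau\le8s.\tag{1}$$
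Let $W$ be the Wasserstein distance for the metric $n^{-1}\|y-y'\|_1$.

**Theorem 5 (causal inference at every temperature).** Let $\varepsilon=(\log n)^{-1/3}$. There is an algorithm, running in time $O(|E|)+n^{1+o(1)}$, that simulates outcomes for any given $(t,x)$ from a law $\hat\nu_{t,x}$ and returns estimates $\widehat{\mathrm{DE}}$ and $\widehat{\mathrm{IE}}$. With probability $1-o(1)$ over the data, uniformly in $A$ and $\vartheta$, statements (a)–(c) hold for all $s\in(0,1]$. In (b) and (c), expectations and probabilities refer to the algorithm's randomness. The constant $C$ depends only on $\kappa$ and $\Theta$.

(a) For every intervention $\Pi$, we have $\mathbb E_\Pi W(\hat\nu_{t,x},P_{\vartheta,t,x})\le C\varepsilon/s+\omega_\Pi(s)$.

(b) The estimates satisfy
$$\mathbb E|\widehat{\mathrm{DE}}-\mathrm{DE}|\le C\varepsilon/s+\mathrm{DE}(\tau+s)-\mathrm{DE}(\tau-s)\le C\varepsilon/s+2\omega_{\mathrm u}(s),$$
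$$\mathbb E|\widehat{\mathrm{IE}}-\mathrm{IE}|\le C\varepsilon/s+2\omega_{\mathrm u}(s)+\omega_0(s).$$

(c) The algorithm returns intervals that cover DE and IE with probability $1-o(1)$, even at phase transitions. Their expected length is at most $C\big(\sqrt\varepsilon+\omega_{\mathrm u}(2\sqrt\varepsilon)+\omega_0(2\sqrt\varepsilon)\big)$.

(d) Suppose the weighted networks converge locally, with uniformly integrable row sums. Fix $\tau$ and $\theta$. For all but countably many $\alpha$, both estimators are consistent, and DE and IE converge to limits determined by the local limit.

Take $s=\sqrt\varepsilon$ and use (1). The errors, averaged over an interval of values of $\alpha$, then tend to zero uniformly over all admissible networks. For DE one may instead fix $\alpha$, for instance $\alpha=0$, and average over $\tau$.

### 1.3 Previous results and credit

**Locality.** On general graphs, locality of the free energy was known for weak interactions [BCKL13] and under a spectral high-temperature condition [MR26]. Ising models with fields of one sign can be treated through the Lee–Yang theorem. Csóka [Cs10] proved that maximum flow is local, which is a zero-temperature precursor of Theorem 1.

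**The Bethe formula.** On locally tree-like graphs it was known in these cases:

* the ferromagnetic Ising model in a uniform field [DM10];
* various models in uniqueness-type regimes [DMS13];
* homogeneous two-spin systems on regular bipartite graphs [SS14];
* Potts and random-cluster models with $q\ge2$ on regular graphs [DMSS14, BBC23].

For irregular tree-like graphs, Can and van der Hofstad [CH25] reduce the random-cluster model to an Ising model with vertex-dependent fields. They prove that the limit exists when those fields have one sign, and leave the general case as a conjecture. Ruozzi [Ru12] proved the one-sided bound $Z\ge Z_B$ for binary attractive models.

**Algorithms.** Approximating the partition function of the ferromagnetic Ising model with mixed fields is equivalent to #BIS, the problem of counting independent sets in bipartite graphs [GJ07]. The best general algorithm is due to Liu and Yin [LY26] and takes time $\exp(\tilde O(n^{1/3}))$.

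Liu and Yin introduced the concave variational principle of Section 2, for binary spins, building on Hazan and Jaakkola [HJ12]. They optimize it globally over low-degree functions. This also estimates $\log Z$ within $\epsilon n$, with an exponent of $n$ that grows as $\epsilon\to0$. By finite differences, their estimator would give a slower route to average effects for binary outcomes.

**What is new.** We show that this variational problem can be solved *locally*, in a number of steps independent of the graph. The reason is that conditional expectation with respect to independent noise does not enlarge the set of vertices on which a function depends. To my knowledge, Theorems 1–5 are new.

The optimization tools are classical: the extragradient method [Ne04] and exponential weights [FS97]. Recursive evaluation of stochastic gradients has been used in multistage stochastic programming [ZJ25]. The graph-cover description of $Z_B$ is due to Vontobel [Vo13]. We prove everything we need from these sources.

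**Limitations.**

* Attractiveness cannot be dropped. Low-temperature antiferromagnets have different free energies on random regular and random bipartite regular graphs, although the local limits agree.
* The running time is exponential in the inverse accuracy, so the rates in Theorem 5 are logarithmic. Polynomial dependence in Theorem 3 would give an FPRAS for #BIS, which remains open.
* The term $\omega_\Pi$ in Theorem 5(a) is necessary. Take the Curie–Weiss model with spontaneous magnetization $m_*>0$, with $\tau=\theta=0$ and $\alpha=\pm1/n$. The two data laws have bounded likelihood ratio, yet their mean outcomes tend to $\pm m_*\tanh m_*$.

## 2. A concave variational principle

An isolated vertex contributes exactly $\log\sum_ae^{u_i(a)}$ to $\log Z$ and can be sampled directly. We therefore assume $d_i>0$ for all $i$.

Order the vertices. Let $\gamma_i(a)$, for $i\in V$ and $a\in S$, be independent standard Gumbel variables shifted to have mean zero. Put $\mathcal F_i=\sigma(\gamma_j:j\le i)$.

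A *policy* is a random configuration $y$ such that each $y_i$ is $\mathcal F_i$-measurable. Its value is
$$J(y)=\mathbb E\Big[H(y)+\sum_i\gamma_i(y_i)\Big].$$

**Lemma 6** (cf. [HJ12, LY26]). Let $H:S^V\to\mathbb R$ be any function. A policy $y$ with law $\nu$ satisfies $J(y)\le\log Z-\mathrm{KL}(\nu\|P)$. For every law $\nu$, some policy with law $\nu$ attains equality.

*Proof.* Let $\pi$ be a probability vector on $S$. By the Gumbel-max identity, $\max_a(\gamma_i(a)+\log\pi(a))$ has mean zero, and the maximizer has law $\pi$. Hence any random spin $a$ with law $\pi$ satisfies $\mathbb E\gamma_i(a)\le\mathrm{Ent}(\pi)$, with equality for the maximizer.

Apply this conditionally on $\gamma_{<i}$. Since $y_{<i}$ is a function of $\gamma_{<i}$,
$$\mathbb E\gamma_i(y_i)\le\mathrm{Ent}(y_i\mid\gamma_{<i})\le\mathrm{Ent}(y_i\mid y_{<i}).$$
Summing over $i$ gives $J(y)\le\mathbb E_\nu H+\mathrm{Ent}(\nu)=\log Z-\mathrm{KL}(\nu\|P)$. The policy $y_i=\arg\max_a(\gamma_i(a)+\log\nu(a\mid y_{<i}))$ has law $\nu$ and attains equality. ∎

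Let $y^*$ be this policy for $\nu=P$, so that $J(y^*)=\log Z$.

For a law $\rho$ on $S$, let $\rho^{-1}:(0,1)\to S$ be its quantile function. For supermodular $\psi:S^2\to[-1,1]$, define
$$\hat\psi(\rho,\rho')=\int_0^1\psi\big(\rho^{-1}(U),\rho'^{-1}(U)\big)\,dU,$$
$$\mathcal C_\psi=\big\{(\varphi,\varphi')\in[-1,2]^S\times[-1,2]^S:\ \varphi(a)+\varphi'(b)\ge\psi(a,b)\text{ for all }a,b\big\}.$$

**Lemma 7** (the north-west corner rule [Ho63]). We have
$$\hat\psi(\rho,\rho')=\min_{(\varphi,\varphi')\in\mathcal C_\psi}\big(\langle\varphi,\rho\rangle+\langle\varphi',\rho'\rangle\big).$$
A minimizer in which $\varphi$ and $\varphi'$ both have oscillation at most $2$ can be computed in $O(q)$ operations.

*Proof.* Integrating the constraint shows that $\hat\psi$ is at most the minimum.

For the converse, note that the pairs $(\rho^{-1}(U),\rho'^{-1}(U))$ form a chain in $S^2$. Extend it to a path from $(1,1)$ to $(q,q)$ with unit steps. Let $\varphi(a+1)-\varphi(a)$ be the increment of $\psi$ along the unique step that moves the first coordinate from $a$ to $a+1$. Define the increments of $\varphi'$ in the same way. Fix the additive constants by $\min\varphi=0$ and $\varphi(1)+\varphi'(1)=\psi(1,1)$.

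Then $\varphi(a)+\varphi'(b)=\psi(a,b)$ on the path. Hence $\langle\varphi,\rho\rangle+\langle\varphi',\rho'\rangle=\hat\psi(\rho,\rho')$.

Given any $(a,b)$, choose $a_0$ with $(a_0,b)$ on the path. If $a>a_0$, the steps from $a_0$ to $a$ occur at heights at least $b$. If $a<a_0$, the steps from $a$ to $a_0$ occur at heights at most $b$. In both cases supermodularity gives
$$\varphi(a)-\varphi(a_0)\ge\psi(a,b)-\psi(a_0,b),$$
which is the required constraint.

The path meets every row and column, so $\varphi(a)=\max_b(\psi(a,b)-\varphi'(b))$ and $\varphi'(b)=\max_a(\psi(a,b)-\varphi(a))$. The first identity shows that $\varphi$ has oscillation at most $2$, so $\varphi\in[0,2]^S$. The second then gives $\varphi'\in[-1,1]^S$. ∎

A *fractional policy* is a family $\rho=(\rho_i)$ of random laws on $S$, with each $\rho_i$ being $\mathcal F_i$-measurable. For each fixed $U$, the configuration $\rho^{-1}(U)=(\rho_i^{-1}(U))_i$ is a policy. Put $g_i=u_i+\gamma_i$. By Lemma 6,
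$$\hat J(\rho):=\int_0^1J(\rho^{-1}(U))\,dU=\mathbb E\Big[\sum_i\langle g_i,\rho_i\rangle+\sum_{ij\in E}w_{ij}\hat\psi_{ij}(\rho_i,\rho_j)\Big]\le\log Z.\tag{2}$$

A *dual field* $\varphi$ assigns to each edge a random pair $(\varphi_{ij},\varphi_{ji})\in\mathcal C_{\psi_{ij}}$. It may depend on all the noise. Set
$$L(\rho,\varphi)=\mathbb E\sum_i\Big\langle g_i+\sum_{j\sim i}w_{ij}\varphi_{ij},\ \rho_i\Big\rangle.$$
Let $\varphi[\rho]$ be the dual field given by Lemma 7, using one fixed orientation and tie-breaking rule for each edge. Let $\rho_i^*$ be the point mass at $y_i^*$. Lemma 7 gives
$$L(\rho,\varphi[\rho])=\hat J(\rho),\qquad L(\rho^*,\varphi)\ge\hat J(\rho^*)=\log Z\quad\text{for every dual field }\varphi.\tag{3}$$

## 3. Proof of Theorem 1

Order the vertices by i.i.d. uniform labels. Let $\mathcal F_i$ be generated by all the labels, together with those $\gamma_j$ whose label is at most that of $i$. Section 2 applies conditionally on the labels, so (2) and (3) still hold.

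**The iteration.** Consider pairs $z=(\rho,\varphi)$ of square-integrable families of vectors in $\mathbb R^S$, with $\rho_i$ being $\mathcal F_i$-measurable. They form a Hilbert space with norm
$$\|z\|^2=\mathbb E\sum_id_i|\rho_i|^2+\mathbb E\sum_i\sum_{j\sim i}w_{ij}|\varphi_{ij}|^2 .$$
Define
$$(K\varphi)_i=\mathbb E\Big[\sum_{j\sim i}\frac{w_{ij}}{d_i}\varphi_{ij}\ \Big|\ \mathcal F_i\Big].$$
Its adjoint is $(K^*\rho)_{ij}=\rho_i$, which is an isometry. Therefore the map
$$\mathcal G(z)=\big(-(g_i/d_i)_i-K\varphi,\ \ K^*\rho\big)$$
is 1-Lipschitz.

Let $\mathrm{Pr}$ be the projection onto the closed convex set of pairs consisting of a fractional policy and a dual field. It acts pointwise: it projects each $\rho_i$ onto the simplex and each $(\varphi_{ij},\varphi_{ji})$ onto $\mathcal C_{\psi_{ij}}$.

Start from the feasible point $z_1$ with every $\rho_i$ uniform and $\varphi\equiv\frac12$. Iterate
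$$\tilde z_k=\mathrm{Pr}\big(z_k-\mathcal G(z_k)\big),\qquad z_{k+1}=\mathrm{Pr}\big(z_k-\mathcal G(\tilde z_k)\big).$$

**Convergence.** Let $z$ be feasible. The two projection inequalities and the Lipschitz bound give
$$2\langle\mathcal G(\tilde z_k),z_{k+1}-z\rangle\le\|z_k-z\|^2-\|z_{k+1}-z\|^2-\|z_k-z_{k+1}\|^2,$$
$$2\langle\mathcal G(z_k),\tilde z_k-z_{k+1}\rangle\le\|z_k-z_{k+1}\|^2-\|z_k-\tilde z_k\|^2-\|\tilde z_k-z_{k+1}\|^2,$$
$$2\langle\mathcal G(\tilde z_k)-\mathcal G(z_k),\tilde z_k-z_{k+1}\rangle\le\|z_k-\tilde z_k\|^2+\|\tilde z_k-z_{k+1}\|^2 .$$
Adding them yields
$$2\langle\mathcal G(\tilde z_k),\tilde z_k-z\rangle\le\|z_k-z\|^2-\|z_{k+1}-z\|^2.\tag{4}$$
Write $\tilde z_k=(\rho^k,\varphi^k)$ and $z=(\rho,\varphi)$. The inner product in (4) equals $L(\rho,\varphi^k)-L(\rho^k,\varphi)$.

Let $\bar\rho=N^{-1}\sum_{k\le N}\rho^k$ and choose $z=(\rho^*,\varphi[\bar\rho])$. Then $\|z_1-z\|^2\le D+\frac94qD\le3qD$. Average (4) over $k\le N$, and use (3) and the linearity of $L$ in $\rho$. Together with (2), this gives
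$$0\le\log Z-\hat J(\bar\rho)\le\frac{3qD}{2N}.\tag{5}$$

**Locality.** Say that $z$ has *range* $\ell$ if $\rho_i$ and $(\varphi_{ij})_{j\sim i}$ are given by an isomorphism-invariant rule applied to $B_\ell(i)$ and to the labels and Gumbel variables in that ball.

For such a function, taking $\mathbb E[\,\cdot\mid\mathcal F_i]$ means integrating out those $\gamma_j$ in the ball whose label exceeds that of $i$. This does not increase the range. The projection at an edge uses only data at its two endpoints. Thus each projected step increases the range by at most one.

The point $z_1$ has range $0$, so $\bar\rho$ has range $2N-1$. Take $N=\lfloor r/2\rfloor\ge r/3$ and set
$$\Phi_r(B_r(i))=\mathbb E\Big[\langle g_i,\bar\rho_i\rangle+\frac12\sum_{j\sim i}w_{ij}\hat\psi_{ij}(\bar\rho_i,\bar\rho_j)\Big].$$
This depends only on $B_r(i)$, and its sum over $i$ is $\hat J(\bar\rho)$. So (5) gives the error bound.

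The bound on $|\Phi_r|$ holds with $C_q=\mathbb E\|\gamma_i\|_\infty$. The set $\mathcal C_\psi$ is Hausdorff-continuous in $\psi$: if $\psi$ changes by at most $\delta$, add $\delta$ to all coordinates and cap them at $2$. Hence every step of the iteration is continuous in the marks, by dominated convergence, and so is $\Phi_r$.

**Optimality.** Let $C(\ell)$ be the Ising model on a cycle of length $2\ell$ with coupling $w$. Put the field $+w/(2r)$ on $\ell$ consecutive vertices and $-w/(2r)$ on the others. A constant configuration has energy $2\ell w$, and every other configuration breaks at least two bonds. Therefore
$$\max H=2\ell w+w\max(0,\ell/r-4).$$

The models $C(3r)\sqcup C(5r)$ and $C(4r)\sqcup C(4r)$ have the same multiset of $r$-balls, and both have $D=32rw$. Their maximal energies differ by $w$, so their values of $\log Z$ differ by at least $w-16r\log2$. For large $w$, any local formula errs by more than $D/(65r)$ on one of them. ∎

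## 4. Proof of Theorem 2

**(a)** By Theorem 1, $n^{-1}\mathbb E\log Z$ is within $5q\,\mathbb Ed_o/r$ of $\mathbb E\Phi_r(B_r(o))$. By continuity and uniform integrability, the latter converges to the corresponding expectation in the local limit. Since $\mathbb Ed_o$ is bounded, letting $r\to\infty$ proves the claim.

**(b)** Delete all edges on cycles of length at most $2r+1$. This changes $\log Z$ by at most $\mathrm{cyc}_r$. The same holds for $\log Z_B$, because an edge of weight zero contributes nothing at the optimum. We may therefore assume that $G$ has girth at least $2r+2$.

An *$M$-lift* $\tilde G$ replaces each vertex by $M$ copies and each edge by a perfect matching between the copies, keeping the marks. By the girth assumption, every $r$-ball of $\tilde G$ is isomorphic to the ball below it. Theorem 1 then places $M^{-1}\log Z(\tilde G)$ and $\log Z(G)$ in the same interval of length $5qD/r$. So for *every* lift,
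$$\big|M^{-1}\log Z(\tilde G)-\log Z(G)\big|\le5qD/r.\tag{6}$$

Now choose the matchings independently and uniformly. Group configurations by their empirical laws $b_i$ and $b_{ij}$ above each vertex and edge. For a law $b$ with $Mb$ integral, write $[b]=\prod_a(Mb(a))!$. Counting configurations and matchings gives
$$\mathbb EZ(\tilde G)=\sum_b\exp\Big(M\sum_i\langle b_i,u_i\rangle+M\sum_{ij\in E}w_{ij}\langle b_{ij},\psi_{ij}\rangle\Big)\prod_i\frac{M!}{[b_i]}\prod_{ij\in E}\frac{[b_i]\,[b_j]}{M!\,[b_{ij}]}.$$
For fixed $G$ the number of terms is polynomial in $M$, and rational points are dense in the polytope of admissible $b$. Stirling's formula therefore gives Vontobel's identity
$$\limsup_{M\to\infty}M^{-1}\log\mathbb EZ(\tilde G)=\log Z_B.$$
Combining it with (6) proves the inequality.

For the last assertion, note that $\mathrm{cyc}_r\le\sum_id_i\mathbf 1\{B_r(i)\text{ is not a tree}\}$. For each fixed $r$ this has expectation $o(n)$, by uniform integrability.

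**(c)** Let $\lambda$ be the fugacity. Replace the hard constraint by a factor $e^{-\beta}$ for each edge with both ends occupied, and call the resulting partition function $Z_\beta$. After reversing the spin order on one side of the bipartition, this model is attractive.

Choose that side by a fair coin. A connected bipartite ball has exactly two proper 2-colourings, so the marked graphs converge locally. Hence (a) applies to $Z_\beta$.

A configuration is determined by its set $F$ of violated edges and by its occupied vertices outside $V(F)$. The latter form an independent set. Therefore
$$Z\le Z_\beta\le Z\,\big(1+e^{-\beta}\max(1,\lambda)^2\big)^{|E|}.$$
Letting $\beta\to\infty$ finishes the proof. ∎

## 5. Proof of Theorem 3

We replace each conditional expectation by a single sample, and the extragradient method by exponential weights.

**Lemma 8.** Let $v,\xi^1,\dots,\xi^N\in\mathbb R^S$, where each $\xi^k$ has oscillation at most $2$. Put $\eta=\sqrt{2\log q/N}$ and
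$$\rho^k(a)\propto\exp\Big(\eta\Big(kv(a)+\sum_{l<k}\xi^l(a)\Big)\Big).\tag{7}$$
Then every law $\rho$ on $S$ satisfies
$$\frac1N\sum_{k=1}^N\langle v+\xi^k,\rho-\rho^k\rangle\le\sqrt{2\log q/N}.$$

*Proof.* Let $\Psi(h)=\eta^{-1}\log\sum_ae^{\eta h(a)}$ and $h_k=kv+\sum_{l\le k}\xi^l$. Then $\rho^k=\nabla\Psi(h_{k-1}+v)$. Convexity and Hoeffding's lemma give, respectively,
$$\Psi(h_{k-1}+v)\le\Psi(h_{k-1})+\langle v,\rho^k\rangle,\qquad\Psi(h_k)\le\Psi(h_{k-1}+v)+\langle\xi^k,\rho^k\rangle+\eta/2.$$
Sum over $k$, and use $\Psi(0)=\eta^{-1}\log q$ and $\Psi(h_N)\ge\langle h_N,\rho\rangle$. ∎

**The algorithm.** Fix any vertex order. For two noise fields, let $\gamma\oplus_i\gamma'$ equal $\gamma$ at vertices $j\le i$ and $\gamma'$ at vertices $j>i$.

For $k=1,\dots,N$, draw an independent *seed*. It consists of a Gumbel field $\gamma^k$ and, for each $i$, a neighbour $j_k(i)$ that equals $j$ with probability $w_{ij}/d_i$.

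Given the seeds, define functions of the noise field recursively:

* $\rho_i^k(\gamma)$ is given by (7), with $v=(u_i+\gamma_i)/d_i$ and $\xi^l=\xi_i^l(\gamma)$.
* $\xi_i^k(\gamma)$ is the potential $\varphi_{ij}$ of Lemma 7 for the two laws $\rho_i^k(\gamma)$ and $\rho_j^k(\gamma\oplus_i\gamma^k)$, where $j=j_k(i)$.

Finally, draw a Gumbel field $\gamma$, a uniform index $k\in\{1,\dots,N\}$ and a uniform $U\in(0,1)$, all independent. Output $\hat Y_i=(\rho_i^k(\gamma))^{-1}(U)$ for every $i$.

**Accuracy.** By induction, $\rho_i^k(\gamma)$ depends only on $\gamma_{\le i}$ and on the seeds numbered below $k$. Let $\mathcal S_k$ be the $\sigma$-field of those seeds. Given $\mathcal S_k$, the family $\rho^k$ is a fractional policy.

We also have $\rho_i^k(\gamma)=\rho_i^k(\gamma\oplus_i\gamma^k)$. Averaging over the $k$th seed therefore gives
$$\mathbb E\big[d_i\xi_i^k\mid\mathcal F_i,\mathcal S_k\big]=\mathbb E\Big[\sum_{j\sim i}w_{ij}\varphi_{ij}[\rho^k]\ \Big|\ \mathcal F_i,\mathcal S_k\Big].$$
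The vector $\rho_i^*-\rho_i^k$ is measurable with respect to $(\mathcal F_i,\mathcal S_k)$. Using (3) conditionally on $\mathcal S_k$, we obtain
$$\mathbb E\sum_i\langle g_i+d_i\xi_i^k,\rho_i^*-\rho_i^k\rangle=\mathbb E\big[L(\rho^*,\varphi[\rho^k])-L(\rho^k,\varphi[\rho^k])\big]\ge\log Z-\mathbb E\hat J(\rho^k).$$
Apply Lemma 8 pathwise at each vertex, multiply by $d_i$, and sum over $i$. The result is
$$\log Z-\frac1N\sum_k\mathbb E\hat J(\rho^k)\le D\sqrt{2\log q/N}.$$

Given the seeds, $k$ and $U$, the output is a policy. By Lemma 6 and convexity of relative entropy, the left side bounds $\mathrm{KL}(\mathrm{Law}(\hat Y)\|P)$.

**Cost.** Generating the seeds takes $O(|E|+qNn)$ operations, using alias tables for the neighbours.

A call at level $k$ computes $\rho_i^1,\dots,\rho_i^k$ at one vertex for one noise field. It makes one recursive call at each level $l<k$, so it generates $2^{k-1}$ calls in total. Each call reads one coordinate of a field described by at most $N$ splices, and accounts for $O(q)$ further operations. One output coordinate therefore costs $O((q+N)2^N)$. ∎

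## 6. Proof of Theorem 4

The case $q=1$ is trivial, so let $q>1$. Treat the edges as the variables, with spins in $\{0,1\}$, ordered by random labels as in Section 3. Put $g_e(a)=a\log\lambda+\gamma_e(a)$.

Lemma 6 holds for any energy. So $\hat J(\rho)=\int_0^1J(\rho^{-1}(U))\,dU$ is at most $\log Z_{RC}$, with equality at $\rho^*$.

**A supergradient.** Let $x_e=\rho_e(1)$. Process the edges in decreasing order of $x_e$, breaking ties by label. Keep an edge if it joins two distinct components of the earlier edges. This is Kruskal's algorithm, and it produces a forest $\mathcal T$.

Every $F\subseteq E$ satisfies
$$\mathrm{comp}(F)\le n-|F\cap\mathcal T|,$$
with equality for the level sets of $x$. It follows that
$$\hat J(\rho)=\mathbb E\Big[\sum_e\langle g_e,\rho_e\rangle+\Big(n-\sum_{e\in\mathcal T}x_e\Big)\log q\Big],\tag{8}$$
$$\log Z_{RC}-\hat J(\rho)\le\mathbb E\Big[\sum_e\langle g_e,\rho_e^*-\rho_e\rangle-\log q\sum_{e\in\mathcal T}(y_e^*-x_e)\Big].\tag{9}$$

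**Making it local.** Call a component *large* if it has more than $R$ vertices. Let $\mathcal T_R$ consist of the edges of $\mathcal T$ that do not merge two large components.

A large component is created from two small ones at most $n/R$ times. Each edge of $\mathcal T\setminus\mathcal T_R$ lowers the number of large components by one. Hence $|\mathcal T\setminus\mathcal T_R|\le n/R$.

An edge $e$ lies in $\mathcal T_R$ exactly when, among the earlier edges, the component of one endpoint is small and misses the other endpoint. This is decided by the values and labels within distance $R+1$ of $e$.

**The iteration.** Run (7) at each edge, with two spin values and $N=R^2$ steps. Use
$$v=g_e/\log q,\qquad\xi_e^k(a)=-a\,\mathbb P\big(e\in\mathcal T_R(\rho^k)\mid\mathcal F_e\big).$$
Each $\rho^k$ is a fractional policy of range $O(kR)$. Replacing $\mathcal T$ by $\mathcal T_R$ in (9) costs at most $(n/R)\log q$. Since $y_e^*-x_e$ is $\mathcal F_e$-measurable, Lemma 8 gives
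$$0\le\log Z_{RC}-\frac1N\sum_k\hat J(\rho^k)\le\frac{|E|\sqrt{2\log2}+n}{R}\,\log q .$$

Replacing $\mathcal T$ by $\mathcal T_R$ in (8) increases its value by an amount between $0$ and $(n/R)\log q$. The resulting expression is $n\log q$ plus a sum of edge terms of range $O(R^3)$. Average over $k$, and give each vertex $\log q$ plus half of each incident edge term. This defines $\Phi$ and proves the error bound.

We have $|\Phi(B_r(i))|\le C_{q,\lambda}(1+\deg i)$, so convergence follows as in Theorem 2(a). The proof of Theorem 2(b) uses attractiveness only through the local formula. It therefore applies to the Potts model, with $u_i=0$, $w_{ij}=\beta$ and $\psi_{ij}(a,b)=\mathbf 1\{a=b\}$. ∎

## 7. Proof of Theorem 5

### 7.1 From relative entropy to Wasserstein distance

Fix $(t,x)$ and write $P=P_{\vartheta,t,x}$. Let $M(s)$ be the mean of $n^{-1}\sum_iy_i$ when $\alpha$ is replaced by $\alpha+s$.

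**Lemma 9.** For every law $\nu$ and every $s>0$,
$$W(\nu,P)\le\frac{2\,\mathrm{KL}(\nu\|P)}{ns}+M(s)-M(-s).$$

*Proof.* First suppose that $\mu$ has finite support. Then $P$ is an attractive model whose spins are the support points.

Policies are closed under coordinatewise maximum and minimum. Supermodularity of $H$ gives
$$J(y\vee y')+J(y\wedge y')\ge J(y)+J(y').$$

Let $\delta=\mathrm{KL}(\nu\|P)$. By Lemma 6 there is a policy $y$ with law $\nu$ and $J(y)=\log Z-\delta$. Let $y^\pm$ be the optimal policies at intercepts $\alpha\pm s$. Optimality of $y^+$ and Lemma 6 give
$$J(y\vee y^+)+s\,\mathbb E\sum_i(y_i\vee y_i^+)\le J(y^+)+s\,\mathbb E\sum_iy_i^+,\qquad J(y\wedge y^+)\le J(y)+\delta.$$
Adding these and using supermodularity, we get
$$s\,\mathbb E\sum_i(y_i-y_i^+)_+\le\delta.$$
Symmetrically, $s\,\mathbb E\sum_i(y_i^--y_i)_+\le\delta$.

The case $\nu=P$ shows that $y^-\le y^*\le y^+$ almost surely. Therefore
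$$|y_i-y_i^*|\le(y_i-y_i^+)_++(y_i^--y_i)_++(y_i^+-y_i^-).$$
Summing over $i$ and taking expectations proves the lemma for finite support.

For general $\mu$, fix $n$ and round each coordinate by a map $\pi$ whose mesh tends to zero. Let $\tilde P\propto e^{H\circ\pi}\mu^{\otimes n}$, where $H$ now denotes the exponent in the definition of $P$. Then $\log(d\tilde P/dP)\to0$ uniformly.

The image $\pi_*\tilde P$ is a finite attractive model, and $\mathrm{KL}(\pi_*\nu\|\pi_*\tilde P)\le\mathrm{KL}(\nu\|\tilde P)$. Apply the finite case and pass to the limit. ∎

### 7.2 Estimating the parameter

As in [BS24], we use maximum pseudo-likelihood. Let $\Lambda(h)=\log\int e^{hy}\mu(dy)$, so that $0<\Lambda''\le1$. Let $\hat\vartheta$ maximize
$$\ell(\vartheta')=\frac1n\sum_i\Big[Y_i\,\vartheta'\cdot\zeta_i-\Lambda\big((AY)_i+\vartheta'\cdot\zeta_i\big)\Big]$$
over $\Theta$. Condition on $(T,X)$, and assume that the design condition holds.

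**The gradient.** We have $\nabla\ell(\vartheta)=n^{-1}\sum_i\zeta_ie_i$, where
$$e_i=Y_i-\Lambda'\big((AY)_i+\vartheta\cdot\zeta_i\big),\qquad\mathbb E[e_i\mid Y_{-i}]=0.$$
For $j\ne i$, setting $Y_i=0$ changes $e_j$ by at most $A_{ij}$. Hence $|\mathbb Ee_ie_j|\le2A_{ij}$. Also $\mathbb Ee_i^2\le1$. It follows that
$$\mathbb E|\nabla\ell(\vartheta)|^2\le(p+2)(1+2\kappa)/n.$$

**The Hessian.** Since $\sum_i|(AY)_i|\le\kappa n$, at most $cn/(2(p+2))$ indices have $|(AY)_i|>2\kappa(p+2)/c$. After removing them, the normalized design matrix still has smallest eigenvalue at least $c/2$. On the remaining indices, $\Lambda''$ is bounded below uniformly over $\Theta$.

Thus $\ell$ is $c'$-strongly concave on $\Theta$ for a constant $c'>0$, and $|\hat\vartheta-\vartheta|\le2|\nabla\ell(\vartheta)|/c'$. So $\hat\vartheta$ is $\sqrt n$-consistent, uniformly in $A$ and $\vartheta$.

Projected gradient ascent computes the maximizer to $\ell_1$-accuracy $\varepsilon/2$ in time $O(|E|+n\log(1/\varepsilon))$. From now on $\hat\vartheta$ denotes the computed value. We work on the event $\|\hat\vartheta-\vartheta\|_1\le\varepsilon$, which has probability $1-o(1)$.

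### 7.3 The four assertions

**(a)** Partition $[-1,1]$ into $\lceil2/\varepsilon\rceil$ equal cells, and let $\pi$ round to their midpoints. The midpoints of the cells of positive $\mu$-mass form the spin set. Apply Theorem 3 with
$$u_i(a)=\log\mu(\pi^{-1}a)+a(\hat\alpha+\hat\tau t_i+\hat\theta^\top x_i),\qquad w_{ij}=A_{ij},\qquad\psi_{ij}(a,b)=ab,$$
and $N=\lceil2\varepsilon^{-2}\log q\rceil$. Since $N=o(\log n)$, the running time is $O(|E|)+n^{1+o(1)}$. Let $\hat\nu_{t,x}$ be the law of the output.

For the analysis, redraw each output coordinate from $\mu$ conditioned on its cell, and call the resulting law $\nu$. The same operation turns the rounded Gibbs measure into $\tilde P\propto e^{H_{\hat\vartheta}\circ\pi}\mu^{\otimes n}$. So Theorem 3 gives $\mathrm{KL}(\nu\|\tilde P)\le\kappa\varepsilon n$.

Moreover $\sup|H_{\hat\vartheta}\circ\pi-H_\vartheta|\le C\varepsilon n$, and $|\log(d\tilde P/dP)|$ is at most twice this supremum. Therefore
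$$\mathrm{KL}(\nu\|P_{\vartheta,t,x})\le C\varepsilon n,\qquad W(\nu,\hat\nu_{t,x})\le\varepsilon.\tag{10}$$
Apply Lemma 9 and average over $\Pi$.

**(b)** Estimate each of $\mathrm{DE}$, $m_{\mathrm u}$ and $m_0$ by averaging its defining statistic over $\lceil\varepsilon^{-2}\rceil$ independent runs, each with a fresh draw of $(t,x)$. The Monte Carlo standard deviation is at most $2\varepsilon$.

We have $m_{\mathrm u}-\frac12\mathrm{DE}=n^{-1}\mathbb E_{\mathrm u}\sum_i(1-t_i)Y_i$, and this statistic is 2-Lipschitz for the metric $n^{-1}\|\cdot\|_1$. The bound for IE therefore follows from (a).

For DE we use the entropy inequality. Let $F$ be bounded and let $P^s\propto e^{sF}P$. By convexity of the log-moment generating function,
$$s\,\mathbb E_\nu F\le\mathrm{KL}(\nu\|P)+\log\mathbb E_Pe^{sF}\le\mathrm{KL}(\nu\|P)+s\,\mathbb E_{P^s}F .$$

Let $f(\sigma)$ denote either $\mathrm{DE}(\tau+\sigma)$ or $m_\Pi(\alpha+\sigma)$, for $|\sigma|\le1$. Let $\hat f(\sigma)$ be its estimate, computed with $\hat\tau$ or $\hat\alpha$ shifted by $\sigma$. Apply the entropy inequality with $F=\pm\sum_it_iy_i$ or $F=\pm\sum_iy_i$, and use (10) at the shifted parameter. This gives
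$$f(\sigma-s)-C\varepsilon/s\le\mathbb E\hat f(\sigma)\le f(\sigma+s)+C\varepsilon/s.\tag{11}$$
Taking $\sigma=0$ proves the first bound for DE.

By the FKG inequality [FKG71], each $\mathbb EY_i$ is nondecreasing in every external field. Its values at $\tau\pm s$ therefore lie between its values at $\alpha-s$ and $\alpha+s$. Hence
$$\mathrm{DE}(\tau+s)-\mathrm{DE}(\tau-s)\le2\omega_{\mathrm u}(s).\tag{12}$$

**(c)** Use (11) with $s=\sqrt\varepsilon$ and $\sigma=\pm s$. By Chebyshev's inequality, the interval
$$\big[\hat f(-s)-(C+1)\sqrt\varepsilon,\ \ \hat f(s)+(C+1)\sqrt\varepsilon\,\big]$$
contains $f(0)$ with probability $1-O(\varepsilon)$. By (11), its expected length is at most $f(2s)-f(-2s)+O(\sqrt\varepsilon)$. Combining the intervals for $\mathrm{DE}$, $m_{\mathrm u}$ and $m_0$ gives one for IE, and (12) gives the stated lengths.

**(d)** Let $F_n(\alpha,\tau)=n^{-1}\mathbb E_{\mathrm u}\log Z$. Attaching i.i.d. marks $(t_i,x_i)$ preserves local convergence. Rounding $\mu$ with mesh $\delta$ changes $F_n$ by $O(\delta)$, uniformly in $n$. By Theorem 2(a), the convex functions $F_n$ therefore converge pointwise to a function $F$ determined by the local limit.

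We have $\partial_\alpha F_n=m_{\mathrm u}$ and $2\partial_\tau F_n=\mathrm{DE}$. The convex function $F(\cdot,\tau)$ is differentiable outside a countable set. At a point of differentiability, $m_{\mathrm u}$ converges and
$$\lim_{s\to0}\limsup_{n\to\infty}\omega_{\mathrm u}(s)=0.$$
The same argument applies to $m_0$ and $\omega_0$.

By convexity and (12), DE lies within $2\omega_{\mathrm u}(s)$ of $2\big(F_n(\alpha,\tau+s)-F_n(\alpha,\tau)\big)/s$. This difference quotient converges for each fixed $s$. Letting $s\to0$ shows that DE converges, and hence so does IE. Consistency follows from (b), by letting $n\to\infty$ and then $s\to0$. ∎

## References

[BBC23] F. Bencs, M. Borbényi, P. Csikvári. Random cluster model on regular graphs. *Comm. Math. Phys.* 399 (2023).

[BCKL13] C. Borgs, J. Chayes, J. Kahn, L. Lovász. Left and right convergence of graphs with bounded degree. *Random Structures Algorithms* 42 (2013).

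[BS24] S. Bhattacharya, S. Sen. Causal effect estimation under network interference with mean-field methods. arXiv preprint, July 2024.

[BS25] S. Bhattacharya, S. Sen. Causal inference under interference: computational barriers and algorithmic solutions. arXiv:2512.08252.

[CH25] V. H. Can, R. van der Hofstad. Random cluster models on random graphs. arXiv:2503.17636.

[Cs10] E. Csóka. Maximum flow is approximable by deterministic constant-time algorithm in sparse networks. arXiv preprint, 2010.

[DM10] A. Dembo, A. Montanari. Ising models on locally tree-like graphs. *Ann. Appl. Probab.* 20 (2010).

[DMS13] A. Dembo, A. Montanari, N. Sun. Factor models on locally tree-like graphs. *Ann. Probab.* 41 (2013).

[DMSS14] A. Dembo, A. Montanari, A. Sly, N. Sun. The replica symmetric solution for Potts models on $d$-regular graphs. *Comm. Math. Phys.* 327 (2014).

[FKG71] C. Fortuin, P. Kasteleyn, J. Ginibre. Correlation inequalities on some partially ordered sets. *Comm. Math. Phys.* 22 (1971).

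[FS97] Y. Freund, R. Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. *J. Comput. System Sci.* 55 (1997).

[GJ07] L. A. Goldberg, M. Jerrum. The complexity of ferromagnetic Ising with local fields. *Combin. Probab. Comput.* 16 (2007).

[HJ12] T. Hazan, T. Jaakkola. On the partition function and random maximum a-posteriori perturbations. *ICML* 2012.

[Ho63] A. J. Hoffman. On simple linear programming problems. *Proc. Sympos. Pure Math.* 7 (1963).

[LY26] J. Liu, Y. Yin. Approximating #BIS in $\exp(\tilde O(n^{1/3}))$ time. arXiv:2611.06657.

[MR26] A. Montanari, M. Ren. Free energy of Ising models under a spectral condition. arXiv:2608.06500.

[Ne04] A. Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. *SIAM J. Optim.* 15 (2004).

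[Ru12] N. Ruozzi. The Bethe partition function of log-supermodular graphical models. *NIPS* 2012.

[SS14] A. Sly, N. Sun. Counting in two-spin models on $d$-regular graphs. *Ann. Probab.* 42 (2014).

[TFS21] E. Tchetgen Tchetgen, I. Fulcher, I. Shpitser. Auto-g-computation of causal effects on a network. *J. Amer. Statist. Assoc.* 116 (2021).

[Vo13] P. Vontobel. Counting in graph covers: a combinatorial characterization of the Bethe entropy function. *IEEE Trans. Inform. Theory* 59 (2013).

[ZJ25] J. Zhang, P. Jaillet. Efficient online mirror descent stochastic approximation for multi-stage stochastic programming. arXiv:2506.15392.
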